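\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\wt}{wt}
\newcommand{\K}{\mathcal{K}}

\title{Howe duality for type I dual pairs in every banal characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\renewcommand{\abstractname}{Résumé}
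\begin{abstract} Soit $F$ un corps local non archimédien de caractéristique différente de $2$. On démontre la dualité de Howe pour les représentations $\ell$-modulaires de toute paire duale de type I sur $F$, sous la seule hypothèse que $\ell$ est banal pour les deux groupes. Les paires métaplectiques et quaternioniques sont comprises. \end{abstract}

\renewcommand{\abstractname}{Abstract}
\begin{abstract} Let $F$ be a non-archimedean local field of characteristic different from $2$. We prove Howe duality for the $\ell$-modular representations of every type I dual pair over $F$, assuming only that $\ell$ is banal for both groups. Metaplectic and quaternionic pairs are included, and the residual characteristic is arbitrary. Starting from the cuspidal case, the proof uses Kudla's filtration and the derived functors of the $\Theta$-lift. It needs neither the MVW involution nor the composition series of degenerate principal series. \end{abstract}

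\section*{Introduction}

Let $F$ be a non-archimedean local field of characteristic different from $2$, whose residue field has cardinality $q$ and characteristic $p$. Howe duality says that the Weil representation of a dual pair over $F$ puts in bijection the irreducible complex representations of the two groups which occur in it as quotients. Trias \cite{Tri20} built the Weil representation and the $\Theta$-lift over fields of characteristic $\ell\neq p$. He showed, under some hypotheses, that the lift of a cuspidal representation is compatible with reduction modulo $\ell$. He also put forward the expectation that Howe duality holds whenever $\ell$ is banal for both groups. For pairs of type II this is a theorem of M\'inguez \cite{Min06}. This article proves it for pairs of type I.

\subsection*{The modular theta correspondence}

Let $R$ be an algebraically closed field of characteristic $\ell\neq p$, and let $\omega$ be the Weil representation over $R$ of an irreducible type I dual pair $(G,H)$. For an irreducible representation $\sigma$ of $H$, the largest $\sigma$-isotypic quotient of $\omega$ is written $\Theta(\sigma)\otimes\sigma$. One says that $\ell$ is \emph{banal} for a group if it divides the pro-order of no compact subgroup. This includes $\ell=0$.

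\begin{theorem}\label{main} Suppose that $\ell$ is banal for $G$ and for $H$. For all irreducible representations $\sigma$ and $\sigma'$ of $H$:
\begin{enumerate}[align=left]
\item[$(\Theta_1)$] $\Theta(\sigma)$ has finite length;
\item[$(\Theta_2)$] its cosocle $\theta(\sigma)$ is irreducible or zero;
\item[$(\Theta_3)$] if $\theta(\sigma)\simeq\theta(\sigma')\neq0$, then $\sigma\simeq\sigma'$.
\end{enumerate} \end{theorem}

The statement is symmetric in $G$ and $H$, and it becomes false if $\ell$ is only assumed banal for one of them (Remark \ref{sharp}).

\paragraph{Earlier work.} Over $\mathbb C$, the theorem is due to Waldspurger \cite{Wal90} for odd $p$, and to Gan--Takeda \cite{GT16} and Gan--Sun \cite{GS17} in general. In the modular setting, Trias \cite{Tri25} proved $(\Theta_1)$ and the cuspidal case for banal $\ell$, and the whole statement for non-quaternionic pairs and all $\ell$ outside an unspecified finite set. His proof follows \cite{GT16}. It depends on a hypothesis (H) about a degenerate principal series of the doubled group, and on the MVW involution, which he constructs over function fields of large characteristic only. Droschl \cite[\S7]{Dro26} then verified (H), and hence Howe duality, for symplectic-orthogonal and unitary pairs and the primes which he calls strongly banal.

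Theorem \ref{main} reaches all banal primes and all pairs of type I. For instance, it applies to $(\mathrm{Sp}_{2n},\mathrm O_{n,n})$ as soon as $q^2$ has order greater than $n$ modulo $\ell$. The explicit bound in the introduction of \cite{Tri25}, which is conditional, asks that $q$ have order greater than $8n$.

\subsection*{Method}

Kudla's filtration singles out two characters $x$ and $y$, and the $\Theta$-lift commutes with Jacquet functors away from them. The resulting induction on highest derivatives comes from \cite{Min08,GT16}; see also \cite{Mui04,Jan14,AM23}. We extend it to self-dual cuspidal representations by counting multiplicities. This leaves the representations whose Jacquet modules all begin with $x$ or $y$.

For these we do not double the group. We add one hyperbolic plane to one of the spaces, which moves $x$ and $y$. We prove that the lift to the larger group is irreducible, and return by a Jacquet functor. Irreducibility comes from the vanishing of the derived lifts of Adams--Prasad--Savin \cite{APS17}. Our descending induction on the degree, and our comparison of socle with cosocle, are adapted from Chen--Zou \cite{CZ23}. They work over $\mathbb C$, assume that $y$ and its dual are absent from the cuspidal support, and use Howe duality as an input.

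Modulo $\ell$ the unramified twists of $x$ form a circle, and a cuspidal support may wind around it. Banality prevents the support from covering the circle twice. This is what makes the argument possible in at least one of the two Witt towers.

\subsection*{Contents}

Section \ref{s1} gathers facts on Jacquet modules, and Section \ref{s2} draws the consequences of Kudla's filtration. Section \ref{s3} proves the vanishing and irreducibility statements. Section \ref{s4} proves Theorem \ref{main}.

\section{Preliminaries}\label{s1}

\subsection{Notations and conventions}

Let $D$ be $F$, a quadratic extension of $F$, or the quaternion division algebra over $F$. Let $W$ and $V$ be hermitian spaces of opposite signs over $D$, with isometry groups $G$ and $H$. A symplectic group is replaced by its metaplectic cover when the other space is orthogonal of odd dimension, and its representations are then genuine. Every irreducible type I pair has this form over a finite extension of $F$. We fix an additive character, a square root of $q$ in $R$, and splitting characters, which define $\omega=\omega_{G,H}$.

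We call a group banal if $\ell$ is banal for it. \emph{The group $H$ is always banal, and so is $G$ unless we say otherwise.} We may assume $\ell\neq2$, since otherwise both spaces are zero.

Let $r_G$ and $r_H$ be the Witt indices. For $i\in\mathbb Z$, let $G_i$ be the group obtained by adding $i$ hyperbolic planes to $W$, and put $G^\pm=G_{\pm1}$; likewise for $H$. Representations of a group which does not exist are zero. Let $\nu$ be the module character of $D^\times$, and let $e\leq\infty$ be the order in $R^\times$ of the cardinality of the residue field of $D$. This is also the order of $\nu$. Since $\GL_k(D)$ is banal exactly when $k<e$, we have
$$r_G<e\quad\text{and}\quad r_H<e .$$

We write $\tau\rtimes\sigma_0$ for normalised induction from the Levi subgroup $\GL_k(D)\times H_{-k}$, and $J_k$ for the normalised Jacquet functor. The splitting character, and the usual genuine character in the metaplectic case, are absorbed in this notation. The conjugate dual of $\tau$ is $\tau^*$. An irreducible representation of $H$ is cuspidal if all $J_k$ with $k\geq1$ kill it. We use the following standard facts \cite{Vig96,Mey15,MS13}; for orthogonal and metaplectic groups see \cite[\S1]{Tri25}.

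\begin{enumerate}[label=(F\arabic*)]
\item For any $\ell\neq p$, the geometric lemma holds. For $\tau$ irreducible and $\sigma,\sigma_0$ admissible, Frobenius reciprocity and Casselman duality give
\begin{align*}
\Hom(\sigma,\tau\rtimes\sigma_0)&=\Hom(J_k\sigma,\tau\otimes\sigma_0),\\
\Hom(\tau^*\rtimes\sigma_0,\sigma)&=\Hom(\tau\otimes\sigma_0,J_k\sigma).
\end{align*}
\item For a banal group, cuspidal representations are projective and injective modulo the centre. Hence induction and Jacquet functors preserve finite length, the constituents of a representation induced from a cuspidal one share its cuspidal support, and all $\mathrm{Ext}$ groups between distinct supports vanish.
\item In a banal general linear group, $\rho^a=\rho\times\dots\times\rho$ is irreducible for $\rho$ cuspidal. If $z$ is a character of $D^\times$ and $\rho\neq z\nu^{\pm1}$, then $z\times\rho$ is irreducible. The representation $z\times z\nu^{-1}$ has two constituents, a Steinberg representation and a character, and their products with $z^a$ are irreducible.
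\end{enumerate}

\subsection{Letters and words}

A \emph{letter} is an irreducible cuspidal representation of some $\GL_k(D)$, up to isomorphism. We write $-\rho$ for $\rho^*$, and $z+i$ for $z\nu^i$ when $z$ is a character of $D^\times$.

A \emph{word} of a finite length representation $\sigma$ of $H$ is a sequence $(\rho_1,\dots,\rho_d)$ such that $\rho_1\otimes\dots\otimes\rho_d\otimes\sigma_c$ occurs in a Jacquet module of $\sigma$, with $\sigma_c$ cuspidal. Words for general linear groups are defined in the same way. We let $\St[z,z-1]$ be the Steinberg representation with word $(z,z-1)$, and $Z[z,z+j-1]$ the character with word $(z,z+1,\dots,z+j-1)$. We call $\rho$ a \emph{first letter} of $\sigma$ if some $\rho\otimes\sigma'$ occurs in some $J_k\sigma$.

If $\sigma$ is irreducible, its words all have the same letters up to order and signs, and there are fewer than $e$ of them. The \emph{weight}
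$$\wt_\sigma(\rho)=\#\{i:\rho_i=\rho\}+\#\{i:\rho_i=-\rho\}$$
is therefore well defined. A self-dual letter has even weight.

By the geometric lemma, the words of $\tau\rtimes\sigma_0$ are the shuffles of $u$, $v^*$ and $w$. Here $uv$ is a word of $\tau$, the sequence $v^*$ is $v$ reversed and negated, and $w$ is a word of $\sigma_0$. By (F3), a character $z$ in a word can be exchanged with an adjacent letter other than $z\pm1$.

\begin{lem}\label{chain} Let $z$ be a character occurring in a word of $\sigma$.
\begin{enumerate}[label=\textup{\alph*)}]
\item It is joined to a first letter of $\sigma$ by letters of this word, in steps of $\pm1$.
\item Suppose that the first occurrence of $z$ has no $z+1$ on its left. Then the word contains distinct letters $z,z-1,\dots,z-i$, with $i\geq0$, such that $z-i$ is a first letter of $\sigma$.
\end{enumerate}\end{lem}

\begin{proof} a) The leftmost letter so joined to $z$ can be moved to the front.

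b) If there is no $z-1$ on the left of $z$ either, move $z$ to the front. Otherwise the first occurrence of $z-1$ lies further left and has no $z$ on its left, and we repeat the argument. \end{proof}

\subsection{Highest derivatives}

For $\tau$ irreducible on a banal $\GL_k(D)$, let $J_\tau\pi$ be the summand of $J_k\pi$ on which $\GL_k(D)$ has the cuspidal support of $\tau$. For a character $z$, let $E_z\pi$ be $J_z\pi$ viewed as a representation of the classical factor. These functors are exact. The next two lemmas only require the Levi subgroups involved to be banal.

\begin{lem}\label{SI} Let $S$ be a set of letters with $S\cap-S=\emptyset$. Let $\tau$ be irreducible with support in $S$, and let $\pi_0$ be irreducible with no first letter in $S$. Then $J_\tau(\tau\rtimes\pi_0)=\tau\otimes\pi_0$. The representation $\tau\rtimes\pi_0$ has a unique irreducible subrepresentation $\pi$, which is also the unique irreducible quotient of $\tau^*\rtimes\pi_0$. Moreover $\pi$ and $S$ determine $\tau$ and $\pi_0$. \end{lem}

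\begin{proof} In the geometric lemma for $\tau\rtimes\pi_0$ or $\tau^*\rtimes\pi_0$, the part supported in $S$ of the largest possible size is $\tau\otimes\pi_0$. Now apply (F1). \end{proof}

For $\pi$ irreducible, let $a_\rho(\pi)$ be the largest $a$ such that some $\rho\otimes\dots\otimes\rho\otimes\pi'$, with $a$ factors $\rho$, occurs in a Jacquet module of $\pi$. Let $\chi_t=(1+t)^{\mathrm{val}\circ\det}$, an unramified character with values in $R[t]/t^N$; the determinant is the reduced norm in the quaternionic case.

\begin{lem}\label{der} Let $\pi$ be irreducible and $a=a_\rho(\pi)\geq1$.
\begin{enumerate}[label=\textup{\alph*)}]
\item There is an irreducible $\pi_0=D_\rho\pi$, without the first letter $\rho$, such that every constituent of $J_{\rho^a}\pi$ is $\rho^a\otimes\pi_0$. We have $\pi\hookrightarrow\rho^a\rtimes\pi_0$ and $(\rho^a)^*\rtimes\pi_0\twoheadrightarrow\pi$. Let $\mu(\pi)$ be the length of $J_{\rho^a}\pi$. If $\rho\neq-\rho$, then $\mu(\pi)=1$ and $(a,\pi_0)$ determines $\pi$.
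\item The classical factor acts semisimply on $B_N=J_{\rho^a}(\rho^a\chi_t\rtimes\pi_0)$ for all $N$, and in particular on $J_{\rho^a}\pi\subset B_1$.
\end{enumerate}\end{lem}

\begin{proof} a) Choose an irreducible quotient $\rho^a\otimes\pi_0$ of $J_{\rho^a}\pi$. By maximality $\rho$ is not a first letter of $\pi_0$. Apply (F1), the geometric lemma and Lemma \ref{SI}.

b) This is clear if $\rho\neq-\rho$. Otherwise the geometric lemma filters $B_N$ by pieces $C_i\otimes\pi_0$, for $0\leq i\leq a$, where $i$ copies of $\rho$ have been reflected. Each $C_i$ is free over $R[t]/t^N$. A uniformiser $\zeta$ in the centre of the general linear factor satisfies $(\zeta-\zeta_i)^M=0$ on $C_i$, with $\zeta_i=c(1+t)^{n(a-2i)}$. Here $c\in R^\times$, $n\neq0$ and $M$ do not depend on $N$.

Let $h$ be an element of the Hecke algebra of the classical factor which kills $\pi_0$. The operator $P_i(\zeta)=\prod_{j\neq i}(\zeta-\zeta_j)^M$ on $B_N$ factors through the $i$-th piece, so $hP_i(\zeta)=0$. The polynomials $P_i$ are coprime over $R((t))$. Hence $t^bh=0$ on $B_N$, for some $b$ independent of $N$. Since $B_{N+b}$ is free over $R[t]/t^{N+b}$, the element $h$ kills $B_{N+b}/t^N=B_N$. A smooth module killed by the annihilator of $\pi_0$ is a sum of copies of $\pi_0$. \end{proof}

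\section{The $\Theta$-lift and its derived functors}\label{s2}

\subsection{Kudla's filtration}

Put $x=\nu^{(1-\lambda)/2}$ and $y=\nu^{(1+\lambda)/2}$, where $\lambda=\dim_DW-\dim_DV+\kappa$. The constant $\kappa$ is $1$, $-1$, $0$, $\frac12$ or $-\frac12$ according as $W$ is symplectic, orthogonal, unitary, quaternionic hermitian or quaternionic skew-hermitian. We only use the following properties:
\begin{itemize}[label=$\bullet$]
\item $x=-y+1$;
\item the characters attached to $(G_i,H_j)$ are $(x-i+j,\;y+i-j)$;
\item exchanging $G$ and $H$ exchanges $x$ and $y$.
\end{itemize}
A letter other than $x$ and $y$ is called \emph{good}.

\begin{theo}[{\cite{Kud86}, \cite[Ch.~3, IV.5]{MVW87}, \cite[\S3]{Tri25}}]\label{kudla} For any $\ell\neq p$, the Jacquet module $J_k\omega$, taken on $H$, has a filtration whose pieces, from $j=0$ at the bottom to $j=k$ at the top, are
$$\mathrm{Ind}\big(Z[y,y+j-1]\otimes C_c^\infty(\GL_{k-j}(D))\otimes\omega_{G_{j-k},H_{-k}}\big).$$
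The induction is from the standard parabolic subgroups of $\GL_k(D)$ and $G$ with Levi factors $\GL_j(D)\times\GL_{k-j}(D)$ and $\GL_{k-j}(D)\times G_{j-k}$. The two copies of $\GL_{k-j}(D)$ act on $C_c^\infty$ by translations, in such a way that the coinvariants of $C_c^\infty\otimes\tau^\vee$ under one copy are $\tau^*$. The symmetric statement holds on $G$, with $x$ in place of $y$. \end{theo}

For $\sigma$ of finite length and $G$ not necessarily banal, put
$$\Theta_i(\sigma)=H_i(H,\omega\otimes\sigma^\vee).$$
These are contravariant functors, and $\Theta_0=\Theta$. They vanish for $i>r_H$, because the chain complex of the building of $H$ gives projective resolutions of that length. We write $\Theta^\pm$ for the lifts to $G^\pm$. Unless specified, a representation of $H_{-k}$ is lifted to $G_{-k}$, so that $x$ and $y$ are unchanged.

Lemmas \ref{ind}, \ref{jac} and \ref{count} only require the Levi subgroups involved to be banal. They also hold with $G$ and $H$ exchanged.

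\begin{lem}\label{ind} Let $\tau$ and $\sigma_0$ be finite length representations of $\GL_k(D)$ and $H_{-k}$.
\begin{enumerate}[label=\textup{\alph*)}]
\item Suppose that no word of $\tau$ ends with a rearrangement of $(y,\dots,y+j-1)$, for $1\leq j\leq k$. Then $\Theta_i(\tau\rtimes\sigma_0)\simeq\tau^*\rtimes\Theta_i(\sigma_0)$, naturally in $\tau$ and $\sigma_0$.
\item If $\tau=Z[y,y+k-1]$, there is an exact sequence
$$\tau^*\rtimes\Theta(\sigma_0)\to\Theta(\tau\rtimes\sigma_0)\to\Theta^{G,H_{-k}}(\sigma_0)\to0 .$$
\end{enumerate}\end{lem}

\begin{proof} By Shapiro's lemma, $\Theta_i(\tau\rtimes\sigma_0)$ is the homology of $\GL_k(D)\times H_{-k}$ with coefficients in $J_k\omega\otimes\tau^\vee\otimes\sigma_0^\vee$. The bottom piece of Theorem \ref{kudla} contributes $\tau^*\rtimes\Theta_i(\sigma_0)$. For $j\geq1$, Shapiro's lemma pairs $Z[y,y+j-1]$ with the first block of a Jacquet module of $\tau^\vee$. By (F2) this has no homology unless a word of $\tau$ ends as in a). In b), only $j=0$ and $j=k$ contribute. \end{proof}

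\begin{lem}\label{jac} Let $\sigma$ have finite length.
\begin{enumerate}[label=\textup{\alph*)}]
\item If $x$ is not in the support of $\tau$, then $J_\tau\Theta(\sigma)$ is filtered by quotients of the $\tau'\otimes\Theta(\sigma')$, where $\tau'\otimes\sigma'$ runs over the composition factors of $J_\tau\sigma$.
\item For a character $z\neq x$ we have $E_z\Theta_i(\sigma)\simeq\Theta_i(E_z\sigma)$. For $z=x$ there is a long exact sequence
$$\cdots\to\Theta_i(E_x\sigma)\to E_x\Theta_i(\sigma)\to\Theta^-_i(\sigma)\to\cdots\to E_x\Theta(\sigma)\to\Theta^-(\sigma)\to0 .$$
\end{enumerate}\end{lem}

\begin{proof} Use Theorem \ref{kudla} on $G$. The pieces with $j\geq1$ have $x$ in their support. By Shapiro's lemma the bottom piece contributes the homology of $H_{-k}$ with coefficients in $\omega_{G_{-k},H_{-k}}\otimes J_k(\sigma^\vee)$. Casselman duality expresses $J_k(\sigma^\vee)$ in terms of $(J_k\sigma)^\vee$. For $k=1$ there are only two pieces. They show that $D^\times$ acts locally finitely on $J_1\Theta_i(\sigma)$, so that $E_z$ is defined there, and they give b). \end{proof}

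In particular, a first letter of $\Theta(\sigma)$ is either $x$ or a first letter of $\sigma$. Also $\Theta^-(\sigma)\neq0$ implies $\Theta(\sigma)\neq0$.

\begin{lem}\label{descent} Let $1\leq j<e$. Suppose that no word of $\sigma$ begins with $(x-n,\dots,x-2,x-1)$, for $1\leq n\leq j$. Then, for $G$ not necessarily banal,
$$\Theta_i(\sigma)\simeq E_{x-1}\cdots E_{x-j}\,\Theta_i^{G_j,H}(\sigma).$$ \end{lem}

\begin{proof} Apply $E_{x-1}\cdots E_{x-j+1}$ to the long exact sequence of Lemma \ref{jac} for $(G_j,H)$. These letters differ from $x-j$. So the terms $\Theta_i(E_{x-j}\sigma)$ become $\Theta_i(E_{x-1}\cdots E_{x-j}\sigma)=0$. Conclude by induction on $j$. \end{proof}

\subsection{Cuspidal supports}

For $\pi$ and $\sigma$ irreducible, put
$$m(\pi,\sigma)=\dim\Hom_{G\times H}(\omega,\pi\otimes\sigma)=\dim\Hom_G(\Theta(\sigma),\pi)=\dim\Hom_H(\Theta(\pi),\sigma).$$
If $m(\pi,\sigma)\neq0$, we call $\pi$ and $\sigma$ \emph{neighbours} and $(\pi,\sigma)$ an \emph{edge}. An edge is \emph{isolated} if $m(\pi,\sigma)=1$ and neither end has another neighbour. Given $(\Theta_1)$, Theorem \ref{main} says that every edge is isolated.

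The next two results are due to Kudla \cite{Kud86,MVW87} over $\mathbb C$, and to Trias \cite[\S4]{Tri25} in banal characteristic. We recall the arguments.

\begin{prop}\label{cusp} If $\sigma$ is cuspidal, then $\Theta(\sigma)$ is irreducible or zero. If it is not zero, there is a unique $s\geq0$ such that the lift of $\sigma$ to $G_{-s}$ is non-zero and cuspidal, and $(x,\dots,x+s-1)$ is the only word of $\Theta(\sigma)$. \end{prop}

\begin{proof} By Rallis' argument \cite[\S3]{Tri25}, the coinvariants $(\omega\otimes\omega^\vee)_G$ embed in a degenerate principal series. As a representation of $H\times H$, the latter is filtered by $C_c^\infty(H)$ and by parabolically induced representations. So it contains $\sigma\otimes\sigma^\vee$ only once. Since $\Theta(\sigma)\otimes\sigma$ is a direct summand of $\omega$, the pairing of $\omega$ with $\omega^\vee$ gives $\dim\End_G\Theta(\sigma)\leq1$.

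By (F2), $\Theta(\sigma)$ is therefore either irreducible cuspidal, or without cuspidal subquotients. Its only possible first letter is $x$, and $E_x\Theta(\sigma)=\Theta^-(\sigma)$. Induction on $r_G$ finishes the proof. \end{proof}

\begin{prop}\label{supp} Let $\sigma$ be irreducible. Then $\Theta(\sigma)$ has finite length. Its constituents $\pi$ all have the same cuspidal support, which determines that of $\sigma$. Up to signs, and for some $s\geq0$, one of the following holds:
\begin{itemize}[label=$\bullet$]
\item the letters of $\pi$ are those of $\sigma$ together with $x,\dots,x+s-1$;
\item the letters of $\sigma$ are those of $\pi$ together with $y,\dots,y+s-1$.
\end{itemize} \end{prop}

\begin{proof} By Proposition \ref{cusp}, applied in both directions, cuspidal neighbours in the two Witt towers determine each other. We show that the cuspidal parts of the supports of $\pi$ and $\sigma$ are such neighbours, and that the letters are related as stated; the ranks then determine $s$.

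For $\sigma$ cuspidal this is Proposition \ref{cusp}. Otherwise embed $\sigma$ in some $\rho\rtimes\sigma_0$. By Lemma \ref{ind}, a constituent of $\Theta(\sigma)$ is a constituent of $\rho^*\rtimes\Theta(\sigma_0)$ or, if $\rho=y$, of $\Theta^{G,H^-}(\sigma_0)$. Induction on $r_H$ applies to both. In the second case the characters attached to $(G,H^-)$ are $-y$ and $y+1$, which accounts for the removed letter $y$. \end{proof}

\subsection{Good letters}

\begin{lem}\label{count} Let $\rho\neq y$ and let $\pi$ be irreducible. Every neighbour $\sigma$ of $\pi$ satisfies $a_\rho(\sigma)\leq a_\rho(\pi)$. If $a=a_\rho(\pi)\geq1$, then for every irreducible $\sigma_0$ we have
$$\sum_\sigma m(\pi,\sigma)\,\mu(\sigma)\leq\mu(\pi)\,m(D_\rho\pi,\sigma_0),$$
the sum being over those $\sigma$ with $a_\rho(\sigma)=a$ and $D_\rho\sigma=\sigma_0$. \end{lem}

\begin{proof} The first claim follows by iterating Lemma \ref{jac} a), with the groups exchanged. Let $\Sigma$ be a quotient of $\Theta(\pi)$ which is a finite direct sum of such $\sigma$. By the same lemma, $J_{\rho^a}\Sigma$ is filtered by $\mu(\pi)$ quotients of $\rho^a\otimes\Theta(D_\rho\pi)$. By Lemma \ref{der} b), the classical factor acts on each of them by a sum of copies of $\sigma_0$. So each has length at most $m(D_\rho\pi,\sigma_0)$. \end{proof}

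\begin{cor}\label{good} Let $(\pi,\sigma)$ be an edge, and suppose that one end has a good first letter. Then so does the other. The edge is isolated if all edges of the pairs $(G_{-k},H_{-k})$, $k\geq1$, are isolated. Here it suffices that $G^-$ and $H$ be banal. \end{cor}

\begin{proof} Lemma \ref{count} applies to the good letter $\rho$ in both directions. So $a_\rho$ takes the same value at both ends of any edge, and the highest derivatives of the ends are neighbours. By hypothesis, all neighbours $\sigma'$ of $\pi$ have the same highest derivative, and so do all neighbours $\pi'$ of $\sigma$. We obtain
$$\sum_{\sigma'}m(\pi,\sigma')\mu(\sigma')\leq\mu(\pi),\qquad\sum_{\pi'}m(\pi',\sigma)\mu(\pi')\leq\mu(\sigma).$$
Hence $\mu(\pi)=\mu(\sigma)$, and each sum has a single term, of multiplicity one. \end{proof}

\section{Vanishing and irreducibility}\label{s3}

\subsection{The category $\K$}

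An irreducible representation is \emph{terminal} if it is not cuspidal and has no good first letter. In this section $\wt$ means $\wt_\sigma$.

If $y+t-1=-y$ for some $t\geq1$, we take $t$ minimal and call
$$A=\{y,y+1,\dots,-y\}$$
the \emph{arc}. Then $t\leq e$, and $t=1$ means $y=-y$. When $e$ is finite, $x=y$ means $t=e$, and $x=-x$ means $t=e-1$. We say that $\sigma$ is \emph{saturated} if the arc exists and $\wt(z)\geq2$ for all $z\in A$. This holds, for example, if a word of $\sigma$ contains every letter of $A$. On $G$ the same definition is made with $x$ in place of $y$.

\begin{defi} We denote by $\K=\K(G,H)$ the category of finite length representations of $H$ whose irreducible constituents $\sigma$ satisfy:
\begin{enumerate}[label=(K\arabic*)]
\item in every word of $\sigma$, every occurrence of $-y$ has an $x$ somewhere on its left;
\item $\sigma$ is not saturated;
\item $x\neq y$ or $\wt(y)=0$.
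\end{enumerate}\end{defi}

All three conditions hold when $\wt(y)=0$. Condition (K1) implies the hypothesis of Lemma \ref{descent} for all $j<e$.

\begin{lem}\label{sat} \
\begin{enumerate}[label=\textup{\alph*)}]
\item Two neighbours are never both saturated.
\item A terminal $\sigma$ which is not saturated satisfies \textup{(K1)}.
\end{enumerate}\end{lem}

\begin{proof} a) Suppose that both arcs $\{y,\dots,-y\}$ and $\{-y+1,\dots,y-1\}$ exist. Then $e$ is finite and they cover $y+\mathbb Z$. By Proposition \ref{supp}, the weights of one neighbour dominate those of the other. If both were saturated, that neighbour would have weight at least $2$ on all of $y+\mathbb Z$, hence at least $e$ letters.

b) Otherwise, by Lemma \ref{chain} b), a word contains distinct letters $-y,\dots,-y-i$ with $-y-i\in\{x,y\}$. If $-y-i=x$, these are $e$ letters. If $-y-i=y$, they contain $A$. Both are impossible. \end{proof}

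\begin{lem}\label{up} Let $\sigma$ be terminal and not saturated, and assume:
\begin{enumerate}
\item[\textup{(U)}] either $\wt(y)\geq2$; or $x\in\{y,-x\}$ and, if the arc exists, $\sigma$ has fewer than $t-1$ letters in it.
\end{enumerate}
Then $y\neq-y$ and $\sigma\in\K(G^+,H)$. The first letters of $\sigma$ are good for $(G^+,H)$. \end{lem}

\begin{proof} Both alternatives exclude $t=1$, so $y\neq-y$. The characters attached to $(G^+,H)$ are $-y$ and $y+1$. They differ from $x$ and $y$, because $e\geq2$ and $y\neq-y$.

If (K1) fails for $(G^+,H)$, a word contains distinct letters $-y-1,\dots,-y-i$, with $1\leq i<e$ and $-y-i\in\{x,y\}$. Suppose that $-y-i=y$. Then $\sigma$ has $t-1$ letters in $A$ and weight at least $2$ on $A\setminus\{\pm y\}$. As $\sigma$ is not saturated, this contradicts (U). Suppose that $-y-i=x$. Then the word consists of the $e-1$ elements of $x+\mathbb Z$ other than $-y$. So $\wt(y)\leq1$, and (U) gives $x\in\{y,y-1\}$. The word then contains $y,\dots,-y-1$, which contradicts (U) again.

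If $A$ does not exist, neither does the arc of $(G^+,H)$, and (K2) and (K3) are automatic. If $t=2$, then (U) forces $\wt(y+1)=\wt(y)=0$, and we are done. If $t\geq3$, then (K3) holds and the new arc is $A\setminus\{\pm y\}$. When $\wt(y)\geq2$ it contains a letter of weight at most $1$, which is (K2). Under the second alternative, saturation would give $t-2$ letters in the new arc. Lemma \ref{chain} a) would then force $y$ or $-y$ to occur as well, contrary to (U). \end{proof}

\subsection{Five cases}

Let $\sigma\in\K$ be irreducible and not cuspidal. We are in one of the following cases. In three of them we attach to $\sigma$ an irreducible subrepresentation $\tau\otimes\sigma_0$ of some $J_k\sigma$, with $k\geq1$.

\begin{enumerate}[label=(\Roman*)]
\item $\sigma$ has a good first letter $\rho$. Take $\tau=\rho^{a_\rho(\sigma)}$ and $\sigma_0=D_\rho\sigma$.
\item $\sigma$ is terminal and $\wt(y)\geq2$.
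\item $\sigma$ is terminal, $\wt(y)\leq1$, and $x$ is a first letter. Take $\tau$ with support in $\{x,-y\}$ and $k$ maximal.
\item The only first letter is $y$, $\wt(y)=1$, and a word begins with $(y,y-1)$. Take $\tau=\St[y,y-1]$.
\item The only first letter is $y$, $\wt(y)=1$, and no word begins with $(y,y-1)$.
\end{enumerate}

In (III)--(V) we have $x\neq y$ by (K3). In (III), $-y$ is not a first letter of $\tau$. So by (F3), $\tau$ is $x^k$ or $\St[x,-y]\times x^{k-2}$.

\begin{lem}\label{cases} In cases \textup{(I)}, \textup{(III)} and \textup{(IV)}, the representation $\sigma$ is a quotient of $\tau^*\rtimes\sigma_0$. Both $\sigma_0$ and $\tau^*\rtimes\sigma_0$ belong to the relevant category $\K$, and Lemma \ref{ind} a) applies to $\tau$ and to $\tau^*$.

In case \textup{(V)}, the characters occurring in a word form an interval $y,y+1,\dots,y+i$, and $\wt(x)=0$. \end{lem}

\begin{proof} The first claim is (F1). Conditions (K2) and (K3) only depend on weights and survive when weights decrease, so for $\K$ we only check (K1).

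(I) We have $\rho\neq-y$ by (K1), so $\pm\rho\neq y$. Removing initial letters $\rho\neq x$ from a word preserves (K1), and so does shuffling in letters $\pm\rho$.

(III) The letter $y$ does not occur in $\tau$. No word of $\tau^*$ ends with $y$, and $y+1$ does not occur in $\tau^*$ when $k\geq2$, as then $e>2$. So Lemma \ref{ind} a) applies.

If $-y$ occurs in $\tau$, then $\sigma_0$ has no letter $\pm y$. In a word of $\tau^*\rtimes\sigma_0$, a letter $-y$ then comes from an initial part of a word of $\tau$, where an $x$ precedes it.

If $\tau=x^k$, the first letters of $\sigma_0$ lie in $\{y,x+1\}$, by maximality of $k$. Should (K1) fail for $\sigma_0$, one of its words would contain $-y,\dots,-y-i$ with $-y-i\in\{y,x+1\}$. This gives $\wt(y)\geq2$, or $e$ letters in $\sigma$. So $\sigma_0$ satisfies (K1), and shuffling in letters $\pm x$ preserves it.

(IV) Here $\tau^*=\St[x,-y]$ and $e>2$, and $\sigma_0$ has no letter $\pm y$. The checks are those of the first part of (III).

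(V) The only possible first letter of $E_y\sigma$ is $y+1$, and its words avoid $\pm y$. Lemma \ref{chain} a) gives the interval. If it contained $-x=y-1$, it would have $e$ letters. If it contained $x$, it would contain $x-1=-y$, which is impossible as $\wt(y)=1$. \end{proof}

\subsection{Vanishing of the higher lifts}

\begin{prop}\label{vanish} For $G$ not necessarily banal, $\Theta_i$ vanishes on $\K(G,H)$ for all $i\geq1$. In particular $\Theta$ is exact on $\K(G,H)$. \end{prop}

\begin{proof} We use induction on $r_H$ and then descending induction on $i$, treating all $G$ in the Witt tower at once. The claim holds for $i>r_H$. Let $\sigma\in\K$ be irreducible. If it is cuspidal, then $\sigma^\vee$ is projective and there is nothing to prove.

In cases (I), (III) and (IV), let $\sigma_1\in\K$ be the kernel of $\tau^*\rtimes\sigma_0\to\sigma$. In the exact sequence
$$\Theta_{i+1}(\sigma_1)\to\Theta_i(\sigma)\to\tau\rtimes\Theta_i(\sigma_0),$$
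both outer terms vanish by induction.

In case (II), Lemma \ref{up} shows that $\sigma$ is in case (I) for $(G^+,H)$. In case (V), there is $j$ with $1\leq j<e$ and $\wt(y+j)=0$: take $j=e-1$ if $e$ is finite, and $j$ large otherwise. Then $\sigma\in\K(G_j,H)$, and $\sigma$ is in case (I) or (III) for that pair. In both situations, $\Theta_i(\sigma)=0$ follows from Lemma \ref{descent}. \end{proof}

\subsection{Irreducibility}

\begin{prop}\label{irr} Let $\sigma\in\K$ be irreducible. Assume that $x\neq-x$, or that $\wt(x)=\wt(y)=0$. Then $\Theta(\sigma)$ is irreducible or zero. In case \textup{(I)} it suffices that $G^-$ and $H$ be banal. \end{prop}

\begin{proof} We use induction on $r_H$. The cuspidal case is Proposition \ref{cusp}. Put $\Pi=\Theta(\sigma)$ and assume $\Pi\neq0$. In cases (I), (III) and (IV), the lift $N=\Theta(\sigma_0)$ is irreducible or zero by induction. By Lemma \ref{cases} and Proposition \ref{vanish} we have
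\begin{equation}\label{emb}\Pi\hookrightarrow\tau\rtimes N .\end{equation}
In cases (III)--(V) the hypothesis gives $x\neq-x$.

\emph{Case} (I). Since $\sigma\hookrightarrow\tau\rtimes\sigma_0$, the lift $\Pi$ is also a quotient of $\tau^*\rtimes N$. By (F1), $J_\tau$ kills no non-zero subrepresentation or quotient of $\Pi$. By Lemma \ref{jac} a), $J_\tau\Pi$ has length at most $\mu(\sigma)$, and all its constituents are $\tau\otimes N$.

Take a proper subrepresentation of $\Pi$ on which $J_\tau$ has maximal length. The sum of the proper subrepresentations containing it is still proper. So $\Pi$ has an irreducible quotient $\pi$, and $D_\rho\pi=N$. As $m(N,\sigma_0)=1$, Lemma \ref{count} gives $\mu(\pi)\geq\mu(\sigma)$. Hence $J_\tau$ kills the kernel of $\Pi\to\pi$, which is therefore zero.

\emph{Case} (II). We only use that $\sigma$ satisfies the hypotheses of Lemma \ref{up}. By that lemma and case (I) for $(G^+,H)$, the lift $\Pi^+=\Theta^+(\sigma)$ is irreducible or zero. Since $-y$ is not a first letter of $\sigma$, Lemma \ref{descent} gives $\Pi=E_{-y}\Pi^+$, and $-y$ is not a first letter of $\Pi$. As $y\neq-y$, Lemma \ref{der} shows that $\Pi=D_{-y}\Pi^+$ is irreducible and determines $\Pi^+$.

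\emph{Case} (III). Let $S=\{x,-y\}$ if $y\neq-y$, and $S=\{x\}$ otherwise. Then $S\cap-S=\emptyset$, the support of $\tau$ lies in $S$, and $\sigma_0$ has no first letter in $S$. By Lemma \ref{SI}, $\sigma$ is the socle of $\tau\rtimes\sigma_0$. So $\Pi$ is a quotient of $\tau^*\rtimes N$.

If $x$ is not a first letter of $N$, put $b=0$ and $N_0=N$. Otherwise put $b=1$ and $N_0=E_xN=\Theta^-(\sigma_0)$. In the latter case $r_G\geq2$, so $e>2$ and $x+1\notin S$. In both cases $N_0$ has no first letter in $S$. So it is irreducible, and $N$ is both the socle of $x^b\rtimes N_0$ and the cosocle of $(x^b)^*\rtimes N_0$.

The product $\tau\times x^b$ is irreducible by (F3). By the above and \eqref{emb}, $\Pi$ is a subrepresentation of $(\tau\times x^b)\rtimes N_0$ and a quotient of $(\tau\times x^b)^*\rtimes N_0$. By Lemma \ref{SI} it is irreducible:
\begin{equation}\label{soc}\Pi=\mathrm{soc}\big((\tau\times x^b)\rtimes N_0\big).\end{equation}

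\emph{Case} (IV). The representation $\sigma$ embeds in some $\tau\rtimes\sigma_0'$, so $\Pi$ is a quotient of $\tau^*\rtimes\Theta(\sigma_0')$. With \eqref{emb}, this shows that every non-zero subrepresentation or quotient of $\Pi$ has the first letter $y$. Now $E_y\sigma$ is irreducible and has no letter $\pm y$. So $E_y\Pi=\Theta(E_y\sigma)$ is irreducible by induction, and hence so is $\Pi$.

\emph{Case} (V). If $\Pi$ has a cuspidal constituent $\pi$, it is a sum of copies of $\pi$ by Proposition \ref{supp}. Then $\Pi=\pi$, by Proposition \ref{cusp} applied to $\pi$.

Otherwise every constituent has $x$ or $y$ as a first letter. As in case (IV), $E_y\Pi$ has length at most one, so at most one constituent has the first letter $y$. Next, $E_x\Pi=\Theta^-(\sigma)$. The characters attached to $(G^-,H)$ are $x+1$ and $y-1=-x$. By Lemma \ref{cases} we have $\wt(y-1)=0$, and $x+1$ occurs in no word of $\sigma$, because $x+1\neq y$ and $x$ occurs in none. Thus $\wt(x+1)=0$ if $x+1$ is self-dual, and case (I) applies to $\sigma$ for $(G^-,H)$.

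So $\Theta^-(\sigma)$ is zero, or irreducible with the first letter $y$. A constituent of $\Pi$ with the first letter $x$ therefore has a word beginning with $(x,y)$. Since neither $x$ nor $y$ is self-dual, we have $y\neq x\pm1$, and this constituent also has the first letter $y$. Hence $\Pi$ has only one constituent. \end{proof}

\section{Proof of Howe duality}\label{s4}

\subsection{A deformation lemma}

Let $\varepsilon^2=0$. For a character $x$, put $x_\varepsilon=x\cdot(1+\varepsilon)^{\mathrm{val}}$, with values in $R[\varepsilon]$.

\begin{lem}\label{deform} Suppose that $x=-x$. Let $\xi$ be irreducible without the first letter $x$, and suppose that $x\rtimes\xi$ is decomposable. Then $I=x_\varepsilon\rtimes\xi$ has an endomorphism $s$ with $s\varepsilon=-\varepsilon s$, whose reduction $\bar s$ modulo $\varepsilon$ is not a scalar and has scalar square. Every endomorphism of $I$ which anticommutes with $\varepsilon$ reduces to a multiple of $\bar s$. \end{lem}

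\begin{proof} By Lemma \ref{der} b) and the geometric lemma, $J_xI=C\otimes\xi$, where $C$ is an $R[\varepsilon]$-linear extension of $x_\varepsilon$ by $x_{-\varepsilon}$. A uniformiser acts on $C$ by a multiple of
$$\begin{pmatrix}1-\varepsilon&c\\0&1+\varepsilon\end{pmatrix}.$$
Each of the two summands of $x\rtimes\xi$ has non-zero $J_x$, so $C/\varepsilon C$ is semisimple. Thus $c\in\varepsilon R$, and $C\simeq x_\varepsilon\oplus x_{-\varepsilon}$ since $\ell\neq2$.

By Frobenius reciprocity, the endomorphisms of $I$ which commute with $\varepsilon$ correspond to the $R[\varepsilon]$-linear equivariant maps $C\to x_\varepsilon$. Those which anticommute with $\varepsilon$ correspond to the maps $C\to x_{-\varepsilon}$. Any map $x_{\pm\varepsilon}\to x_{\mp\varepsilon}$ vanishes modulo $\varepsilon$. So endomorphisms of the first kind reduce to scalars, and those of the second kind reduce to multiples of $\bar s$, where $s$ is the projection onto $x_{-\varepsilon}$. The two projections are independent modulo $\varepsilon$, so $\bar s$ is not a scalar. Finally $s^2$ is of the first kind. \end{proof}

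\subsection{Proof of Theorem \ref{main}}

Statement $(\Theta_1)$ is part of Proposition \ref{supp}. We show by induction on $r_G+r_H$ that every edge $(\pi,\sigma)$ is isolated.

If one end has a good first letter, this is Corollary \ref{good}. If one end is cuspidal, it follows from Propositions \ref{cusp} and \ref{supp}. So we may assume that all representations joined to $\sigma$ by a chain of edges are terminal. Those on the same group have the same weights, by Proposition \ref{supp}. By Lemma \ref{sat} a) and symmetry, we may also assume that $\sigma$ is not saturated.

We will use the following observation. Suppose that $\sigma$ has the first letter $y$ and that $\wt_\sigma(y)=1$. By Lemma \ref{ind} a) for $(G^-,H)$,
\begin{equation}\label{low}\Theta^-(\sigma)\ \text{ is a quotient of }\ y^*\rtimes\Theta^-(E_y\sigma).\end{equation}
In particular, every non-zero quotient of $\Theta^-(\sigma)$ has the first letter $y$.

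\paragraph{First case: (U) holds.} Condition (U) only depends on weights, so it holds for every neighbour $\sigma'$ of $\pi$. The argument for case (II) of Proposition \ref{irr} gives $\Theta(\sigma)=\Theta(\sigma')=\pi$. It also shows that $\Theta^+(\sigma)$ and $\Theta^+(\sigma')$ are irreducible and isomorphic.

Now $\sigma$ has a good first letter for $(G^+,H)$, and the induction hypothesis covers the pairs $(G_{1-k},H_{-k})$ for $k\geq1$. Corollary \ref{good} gives $\sigma'\simeq\sigma$.

\paragraph{Second case: $\wt_\sigma(y)\leq1$ and $x\notin\{y,-x\}$.} Let $\sigma'$ be a neighbour of $\pi$. Both $\sigma$ and $\sigma'$ belong to $\K$ by Lemma \ref{sat} b). Proposition \ref{irr} gives $\Theta(\sigma)=\Theta(\sigma')=\pi$, and it remains to show that $\sigma'\simeq\sigma$.

If $\pi$ has the first letter $y$, then $\Theta(E_y\sigma)=E_y\pi=\Theta(E_y\sigma')$ is non-zero. By induction $E_y\sigma\simeq E_y\sigma'$, so $\sigma\simeq\sigma'$ by Lemma \ref{der}.

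Suppose now that $x$ is the only first letter of $\pi$. We claim that $x$ is a first letter of $\sigma$. If not, $\Theta^-(\sigma)=E_x\pi\neq0$. Then \eqref{low} gives $\Theta^-(E_y\sigma)\neq0$, whence $E_y\pi=\Theta(E_y\sigma)\neq0$, a contradiction. So $\sigma$, and likewise $\sigma'$, is in case (III).

We mark the data attached to $\sigma'$ with a prime. By \eqref{soc} and Lemma \ref{SI}, we have $\tau\times x^b\simeq\tau'\times x^{b'}$ and $N_0\simeq N_0'$. If $b=b'$, then $\tau\simeq\tau'$ and $N\simeq N'$. Induction gives $\sigma_0\simeq\sigma_0'$, and so $\sigma\simeq\sigma'$.

Suppose that $b=1$ and $b'=0$, so that $\tau'=\tau\times x$. Let $\sigma''$ be the socle of $x\rtimes\sigma_0'$. As $\sigma'$ is the socle of $\tau'\rtimes\sigma_0'$, it embeds in $\tau\rtimes\sigma''$. Hence $\Theta(\sigma'')\neq0$ by Lemma \ref{ind} a). This lift is a quotient of $x^*\rtimes N_0$, whose cosocle is $N$. So $\sigma''$ and $\sigma_0$ are both neighbours of $N$, and only one of them has the first letter $x$. This contradicts the induction hypothesis. The case $b=0$, $b'=1$ is symmetric.

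\paragraph{Third case: $x\in\{y,-x\}$ and (U) fails.} Here $\wt_\sigma(y)\leq1$, the arc exists, and $\sigma$ has at least $t-1$ letters in it. Recall that $\pi$ and $\sigma$ have at most $e-1$ letters.

\smallskip
\emph{Suppose that $x=y$.} Then $t=e$, so $\pi$ has no more letters than $\sigma$, and $\wt_\pi(y)\leq1$ by Proposition \ref{supp}. Both $\pi$ and $\sigma$ have $y$ as their only first letter, and $y\neq-y$.

We have $\Theta^-(\sigma)=0$: otherwise \eqref{low} and Lemma \ref{jac} b) would give $\Theta(\sigma)$ a word beginning with $(y,y)$. So $E_y\Theta(\sigma)$ is a quotient of $\Theta(E_y\sigma)$, and $m(\pi,\sigma)\leq m(E_y\pi,E_y\sigma)$. The same holds for every edge meeting $(\pi,\sigma)$. Induction and Lemma \ref{der} show that $(\pi,\sigma)$ is isolated.

\smallskip
\emph{Suppose that $x=-x$.} Then $y=x+1$ and $t=e-1$, and $\sigma$ has at least $e-2$ letters in $A$, which does not contain $x$. If $\pi$ has more letters than $\sigma$, it has exactly one more, namely $x$. In all cases, both $\pi$ and $\sigma$ satisfy
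$$\wt(y)\leq1\quad\text{and}\quad\wt(x)\leq2 .$$
Call an edge an \emph{$x$-edge} if both ends have the first letter $x$, and define \emph{$y$-edges} likewise. By Lemma \ref{count}, an edge $(\pi,\sigma)$ is an $x$-edge as soon as $\sigma$ has the first letter $x$. It is a $y$-edge as soon as $\pi$ has the first letter $y$.

\emph{Step 1: every edge is an $x$-edge or a $y$-edge.} Otherwise $x$ is the only first letter of $\pi$, and $y$ is the only first letter of $\sigma$. Then $E_x\pi$ is a quotient of $\Theta^-(\sigma)$. By \eqref{low}, $\pi$ has a word beginning with $(x,y)$. Hence $e>2$ and $\pi\hookrightarrow Z[x,y]\rtimes\pi_1$ for some irreducible $\pi_1$.

Apply Lemma \ref{ind} b) with the groups exchanged. Since $x$ is not a first letter of $\sigma$, the latter is not a quotient of $Z[x,y]^*\rtimes\Theta(\pi_1)$. So it is a neighbour of $\pi_1$ for the pair $(G_{-2},H)$. As $y\neq y-2$, Lemma \ref{count} shows that $y$ is a first letter of $\pi_1$. Then $\wt_\pi(y)\geq2$, a contradiction.

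It follows that the edges at a given vertex are all $x$-edges or all $y$-edges. By Lemma \ref{count}, induction and Lemma \ref{der}, a vertex lies on at most one $y$-edge, and this edge has multiplicity one. It remains to prove the same for $x$-edges.

\emph{Step 2: $x$-edges at $\pi$.} For an $x$-edge $(\pi,\sigma)$, the derivatives $\pi_0=D_x\pi$ and $\sigma_0=D_x\sigma$ are neighbours, by Lemma \ref{count}. By induction they determine each other, and $\pi_0$ is the cosocle of $\Theta(\sigma_0)$. By (F1) and Lemma \ref{der} b),
$$\Hom(x\rtimes\Theta(\sigma_0),\pi)=\Hom(x\rtimes\pi_0,\pi).$$
Let $d$ be the dimension of this space. Since $J_x(x\rtimes\pi_0)$ has length $2$, we have $d\,\mu(\pi)\leq2$.

The direct sum of the other ends $\sigma$ of the $x$-edges at $\pi$ embeds in $x\rtimes\sigma_0$. So $\sum m(\pi,\sigma)\leq d$ by Lemma \ref{ind} a). Lemma \ref{count} bounds the same sum by $\mu(\pi)$. Hence the sum is at most $1$.

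\emph{Step 3: $x$-edges at $\sigma$.} Suppose that $\sigma$ lies on $x$-edges with two distinct ends $\pi$ and $\pi'$. Both are quotients of $x\rtimes\pi_0$, and together they exhaust its $J_x$. Therefore
$$x\rtimes\pi_0\simeq\pi\oplus\pi',\qquad\mu(\sigma)=\mu(\pi)=1 .$$

Assume first that $-y$ is a first letter of $\sigma_0$. It is a good letter, so $\pi_0\hookrightarrow(-y)\rtimes\pi_1$ for some irreducible $\pi_1$, which has no letter $\pm x$ or $\pm y$. As $\pi$ and $\pi'$ are terminal, both embed in $\tau\rtimes\pi_1$ with $\tau=\St[x,-y]$. This is impossible, since $J_\tau(\tau\rtimes\pi_1)$ is irreducible by the geometric lemma.

So the only possible first letter of $\sigma_0$ is $y$. Then no word of $x\rtimes\sigma_0$ contains $-y$, and $x\rtimes\sigma_0\in\K$.

We claim that $\Theta(\sigma_0)=\pi_0$. If $\pi_0$ is cuspidal, then $\Theta(\sigma_0)$ is semisimple and the claim is clear. Otherwise no constituent of $\Theta(\sigma_0)$ has the letter $x$, so each has the first letter $y$. And $E_y\Theta(\sigma_0)=\Theta(E_y\sigma_0)$ is irreducible by Proposition \ref{irr}, as $x$ and $y$ have weight $0$ in $E_y\sigma_0$. This proves the claim.

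Apply $\Theta$ to the composite $\varphi:x\rtimes\sigma_0\twoheadrightarrow\sigma\hookrightarrow x\rtimes\sigma_0$. We obtain maps
$$x\rtimes\pi_0\to\Theta(\sigma)\to x\rtimes\pi_0 .$$
The first is surjective, hence bijective because $\Theta(\sigma)$ surjects onto $\pi\oplus\pi'$. The second is injective by Proposition \ref{vanish}, hence bijective too. So $\varphi^2\neq0$, and $x\rtimes\sigma_0=\sigma\oplus\sigma_1$ with $\Theta(\sigma_1)=0$. Moreover $\sigma_1\neq0$, since $\mu(\sigma)=1$.

Let $s$ be given by Lemma \ref{deform} for $\sigma_0$. The algebra $\End(x\rtimes\sigma_0)$ has dimension at most $2$, so $\bar s$ acts on $\sigma$ and $\sigma_1$ by scalars $c$ and $c_1$. They satisfy $c\neq c_1$ and $c^2=c_1^2$, whence $c\neq0$.

By Lemma \ref{ind} a), $\Theta(s)$ is an endomorphism of $x_{-\varepsilon}\rtimes\pi_0$ which anticommutes with $\varepsilon$. On the image of $\varepsilon$ it acts by $\Theta(\bar s)=c$. So its reduction modulo $\varepsilon$ is the non-zero scalar $-c$. Since $x\rtimes\pi_0$ is decomposable, this contradicts Lemma \ref{deform} for $\pi_0$. The proof of Theorem \ref{main} is complete. \qed

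\begin{rem}\label{sharp} Banality for one group is not enough, as the following variant of the counter-example in \cite{Tri25} shows. Let $G=\mathrm{SL}_2(F)$ and let $V$ be split of dimension $2n\geq6$. Let $\ell$ be odd, with $q^{n-1}=-1$ and $q^2\neq1$ in $R$. Then $G$ is banal.

In the Schr\"odinger model, the map $\phi\mapsto(g\mapsto\omega(g)\phi(0))$ sends $\Theta(1_H)$ to the principal series $\nu^{n-1}\rtimes1$. The quadratic form is a surjective submersion $V\setminus\{0\}\to F$. So the image contains all sections supported on the big cell, and the map is onto.

Now $\nu^{n-1}$ has order $2$ and differs from $\nu^{\pm1}$. The representation $\nu^{n-1}\times1$ of $\GL_2(F)$ is therefore irreducible and isomorphic to its twist by $\nu^{n-1}$. Its restriction $\nu^{n-1}\rtimes1$ to $G$ is semisimple and reducible, so $(\Theta_2)$ fails. \end{rem}

\end{document}
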